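\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.05in]{geometry}

\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\sL}{\mathsf L}
\newcommand{\sY}{\mathsf Y}
\newcommand{\kk}{\Bbbk}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ve}{\varepsilon}
\newcommand{\vd}{\mathrm{vd}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\SW}{\operatorname{SW}}
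\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ell}{\operatorname{Ell}}
\newcommand{\Res}{\operatornamewithlimits{Res}}
\newcommand{\sumSW}{\sum\nolimits^{\mathrm{SW}}}

\begin{document}

\title[The rank two DMVV formula]
{The rank two DMVV formula\\
from Donaldson $=$ Seiberg-Witten\\ and a curve of genus two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the virtual elliptic genera of moduli spaces of stable rank
$2$ sheaves, twisted by determinant line bundles, on every complex
projective surface with $b_1=0$ and $p_g>0$. The answer is a sum of
Borcherds type products over the Seiberg-Witten classes. This proves
the rank $2$ Dijkgraaf-Moore-Verlinde-Verlinde formula conjectured by
G\"ottsche and Kool. Its constant term in $q$ is the Verlinde formula
conjectured by G\"ottsche, Kool and Williams. The proof starts from
Witten's formula for Donaldson invariants and passes through Hecke
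correspondences and a Seiberg-Witten curve of genus two.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth connected complex projective surface with $b_1=0$
and $p_g>0$. We write $K$ for its canonical class and $\chi_h$ for
$\chi(\mathcal O_X)$. Let $M=M_H(\xi,n)$ be the moduli space of
Gieseker $H$-semistable sheaves of rank $2$ with $c_1=\xi$, $c_2=n$.
We assume that all of them are stable. Then $M$ has a virtual tangent
bundle $T^\vir$ and a virtual fundamental class of dimension
\[
  \vd=4n-(\xi^2)-3\chi_h .
\]
For $a\in H^2(X,\Z)$, let $\SW(a)$ be the Seiberg-Witten invariant of
the canonical spin$^c$ structure twisted by $a$. Its first Chern class
is $c=2a-K$, and $(c^2)=(K^2)$ whenever $\SW(a)\ne0$. We abbreviate
\[
  \sumSW(\bullet):=2^{(K^2)-\chi_h+2}\sum_a(-1)^{(a,\xi)}\SW(a)\,(\bullet).
\]
G\"ottsche, Nakajima and Yoshioka \cite{GNY2} deduced Witten's
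conjecture \cite{Wi} for $X$ from Mochizuki's formula \cite{Mo}. With
the complex orientation, their theorem says that for
$\alpha\in H^2(X)$
\begin{equation}\label{eq:Witten}
  \int_{[M]^\vir}e^{\mu(\alpha+\lambda\,\mathrm{pt})}
  =[p^{\vd}]\sumSW
  \exp\Bigl(p^2\bigl(2\lambda+\tfrac12(\alpha^2)\bigr)-p\,(c,\alpha)\Bigr).
\end{equation}
Here $\mu$ is Donaldson's map, and $[p^d]$ takes the coefficient of $p^d$.

Similar formulas are expected for finer invariants of $M$: the Euler
number \cite{VW}, the $\chi_y$-genus \cite{GK1}, and holomorphic Euler
characteristics of determinant line bundles \cite{GKW}. All these
invariants are specializations of the twisted elliptic genus. Put
\[
  \theta(x)=(e^{x/2}-e^{-x/2})\prod_{n\ge1}
  \frac{(1-q^ne^x)(1-q^ne^{-x})}{(1-q^n)^2},
\]
and let $\Phi_f$ denote the multiplicative class of a power series $f$.
We define
\[
  \Ell(M,\alpha):=\int_{[M]^\vir}\Phi_f(T^\vir)\,e^{\mu(\alpha)},
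  \qquad f(x)=\frac{x\,\theta(x+m)}{\theta(x)} .
\]
For $\alpha=0$ this is the virtual elliptic genus \cite{FG} in the
variables $q$ and $y=e^{-m}$.

For Hilbert schemes of points, the generating function of elliptic
genera is an infinite product. It was found by Dijkgraaf, Moore,
Verlinde and Verlinde \cite{DMVV} and proved by Borisov and Libgober
\cite{BL}. G\"ottsche and Kool \cite{GK2} conjectured a rank $2$
analog. To state it, we attach to $\phi=\sum\phi(n,l)q^ny^l$ the products
\[
  \sL_j(\phi;s):=\prod_{d\ge1,\ n\ge0,\ l}(1-s^dq^ny^l)^{d^j\phi(dn,l)} .
\]
Let $\wp$ be the Weierstrass function of the lattice $2\pi i\Z+\Z\log q$.
When no argument is shown, $\theta$, $\wp$ and their derivatives are
evaluated at $m$. We need the weak Jacobi forms
\[
  \phi_{0,1}=12\wp\,\theta^2=y+10+y^{-1}+O(q),\qquad
  \phi_{0,2}=\wp''\theta^4=y+4+y^{-1}+O(q).
\]

\begin{Theorem}\label{thm:main}
$\Ell(M,\alpha)$ is the coefficient of $p^{\vd}$ in
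\begin{multline*}
  \frac1{\sL_0(\phi_{0,1};p^2)^{\chi_h}}
  \left(\frac{\sL_0(\phi_{0,2};p^4)^{1/2}}{\sL_0(\theta'^2;p^2)^2}\right)^{(K^2)}
  \frac{\sL_1(\theta\theta';p^2)^{2(K,\alpha)}}
       {\sL_2(\theta^2;p^2)^{(\alpha^2)/2}}\\
  \times\sumSW
  \left(\frac{\sL_0(\theta';-p)}{\sL_0(\theta';p)}\right)^{(c,K)}
  \left(\frac{\sL_1(\theta;p)}{\sL_1(\theta;-p)}\right)^{(c,\alpha)/2}.
\end{multline*}
\end{Theorem}

The case $\alpha=0$ is the conjecture of \cite{GK2}; see
Remark~\ref{rem:GK}. The case $q=0$ is the formula for twisted
$\chi_y$-genera conjectured in \cite{GKW}. If we further put
$p=zy^{1/2}$ and let $y\to0$, we get the $K$-theoretic version of
\eqref{eq:Witten}, also conjectured there:
\[
  \chi^\vir(M,\mu(\alpha))=[z^\vd]\,
  (1-z^2)^{-((\alpha-K)^2)/2-\chi_h}
  \sumSW\left(\frac{1-z}{1+z}\right)^{(c,\alpha-K)/2}.
\]
Along the way we prove the shape predicted in \cite{GK2} for an
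arbitrary genus, that is, for the virtual cobordism class
(Corollary~\ref{cor:cobordism}).

Let us recall what was known. For a $K3$ surface the conjecture of
\cite{GK2} reduces to \cite{BL}, as $M$ is deformation equivalent to a
Hilbert scheme. In general, \cite{GK1,GK2,GKW} use Mochizuki's formula to
express the invariants through universal series, and check the
conjectures to finite order in examples. A blow-up formula for
$\chi_y$-genera is proved in \cite{KLT}. The recent work \cite{AKL}
concerns the vertical part of Vafa-Witten theory, which is
complementary to the part considered here. See \cite{GKMT} for a survey.

Our proof does not try to evaluate Mochizuki's residue for the elliptic
genus. It has three steps.

First, Hecke correspondences give a recursion which reduces every
descendant integral on $M$ to \eqref{eq:Witten}. It is the counterpart,
on a compact surface, of Nekrasov's $qq$-character equation \cite{Nek},
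and its geometry is that of \cite{Neg}. We solve it in closed form on a
rational curve (Theorem~\ref{thm:desc}). The leading term of the
solution is the curve of Marshakov and Nekrasov \cite{MN}. The next
terms resemble free energies of $\beta$-ensembles \cite{Ch}.

Second, $\log\Phi_f(T^\vir)$ is quadratic in descendants, so a genus is
a Gaussian integral of this solution. For the elliptic genus the saddle
point is a curve of genus two, as expected in physics \cite{HIV}. The
coefficient of $(K^2)$ contains a contour integral which is not local on
the curve. The key point is that its nonlocal part cancels when we
compare rank $2$ with rank $1$, because of the five term relation for
the dilogarithm (Lemma~\ref{lem:five}). What remains depends only on two
Weierstrass points.

Third, the curve is symmetric under $q\leftrightarrow p^2$. So the
remaining series have Jacobi forms as coefficients in both variables,
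and an argument in the style of Aoki \cite{Ao} identifies them with
infinite products.

\section{Preliminaries -- descendants and Hecke correspondences}

\subsection{Descendants}
We treat the ranks $r=1$ and $r=2$ together. For $r=2$ let
$M_n=M_H(\xi,n)$. For $r=1$ let $M_n=X^{[n]}$ and $\vd=2n$; in this case
we also allow $p_g=0$. We put
\[
  e_X=c_2(X),\qquad \td_2=\frac{K^2+e_X}{12},\qquad \Lambda=ip .
\]

Let $\cE$ be the universal sheaf, formally twisted by $\det^{-1/r}$. Its
Chern character is a well defined class on $M_n\times X$. Let
$\rho\colon H^*(X)[x]\to H^*(M_n\times X)$ be the $H^*(X)$-linear map
with $\rho(x^k)=k!\ch_k(\cE)$. Thus $\rho(1)=r$, $\rho(x)=0$ and
$\mu(\alpha)=-\int_X\rho(\alpha x^2/2)$. We set
\[
  Y(x):=\sum_k(-1)^kc_k(\cE)x^{r-k}=x^r\exp\rho(h_x),\qquad
  h_x(x_1):=\log(1-x_1/x).
\]
Let $\DD$ be the graded polynomial ring in the symbols
$\int_X\gamma\,c_k(\cE)$, where $k\ge2$ and $\gamma$ runs over a
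homogeneous basis of $H^*(X)$. It contains $\int_X\rho(g)$ for every
$g$. For $P\in\DD$ put
\[
  \langle P\rangle:=\sum_np^{\vd}\int_{[M_n]^\vir}P .
\]

For $r=2$ we assume until \S\ref{subsec:remove} that
\begin{equation}\label{eq:star}
  \text{every $\mu$-semistable sheaf with $c_1=\xi$ and $c_2\le n_0$ is
  $\mu$-stable}.
\end{equation}
Here $n_0$ is fixed, and we ignore powers of $p$ beyond the virtual
dimension of $M_{n_0}$.

\subsection{The recursion}
Let $\kk$ be an Artinian local $\C$-algebra with maximal ideal $\fm$.

\begin{Proposition}\label{prop:Hecke}
Let $g$ be a polynomial with coefficients in $\fm\otimes H^*(X)$, and
put $G=g''+\frac1{24}(K^2-2e_X)g''''$. Then the $H^*(X)$-valued series
\begin{equation}\label{eq:DS}
  \left\langle e^{\int_X\rho(g)}\left(Y(x+K/2)
  +\frac{\Lambda^{2r}e^{-G(x)}}{Y(x-K/2)}\right)\right\rangle
\end{equation}
contains no negative power of $x$.
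\end{Proposition}

\begin{proof}
We use the derived moduli stacks of sheaves with fixed determinant
\cite{STV}. Let $\mathbf Z$ be the derived stack of triangles
$E'\to E\to L\otimes\mathcal O_s$, where $E\in M_n$, $s\in X$, $L$ is a
line, and the second map is nonzero. It is equivalent to require that
$E'\in M_{n+1}$ and the connecting map is nonzero. Indeed a nonsplit
extension of $\mathcal O_s$ by $E'$ is torsion free, and $\mu$-stability
is not affected by the modification.

So $\mathbf Z$ is the derived projective bundle of one dimensional
quotients of $\cE$ over $M_n\times X$. It is also that of lines in
$\cE\otimes K^{-1}[-1]$ over $M_{n+1}\times X$ (cf.\ \cite{Neg}).
Resolve $\cE$ by a two term complex of vector bundles. In either
description $\mathbf Z$ becomes the derived zero locus of a section of a
vector bundle on an ordinary projective bundle. Let $h$ be a polynomial,
and normalize $L$ like $\cE$. By the functoriality of virtual classes
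\cite{Kh}, $h(c_1(L))\cap[\mathbf Z]^\vir$ pushes forward to the
virtual class of the base multiplied by
\[
  [x^{-1}]\,\frac{h(x)}{Y(x)}\qquad\text{and}\qquad
  (-1)^{r+1}[x^{-1}]\,h(x)Y(x+K)
\]
respectively.

Let $\ve_1,\ve_2$ be the Chern roots of $T_X$. By Riemann-Roch for the
diagonal, passing from $E$ to $E'$ decreases $\int_X\rho(g)$ by the value
at $x=c_1(L)$ of
\[
  \frac{(1-e^{-\ve_1\partial_x})(1-e^{-\ve_2\partial_x})}{\ve_1\ve_2}\,g(x)
  =G(x+K/2).
\]
Now push the class $h(c_1(L))\,e^{\int_X\rho(g)}(E')$ forward to $X$ in
the two ways, replace $x$ by $x-K/2$, and use
$\Lambda^{2r}=(-1)^rp^{2r}$.
\end{proof}

\begin{Lemma}\label{lem:unique}
A linear functional on $\DD$ which satisfies
Proposition~\ref{prop:Hecke} is determined by its restriction to the
subring generated by the $\int_X\gamma\,c_k(\cE)$ with $k\le r$. Its part
supported in degrees congruent to a given integer modulo $2r$ satisfies
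the proposition as well.
\end{Lemma}

\begin{proof}
Replace $x$ by $x-K/2$ in \eqref{eq:DS} and expand in $g$. For $k>r$ and
homogeneous $P$, the relations express the value on
$P\int_X\gamma\,c_k(\cE)$ as the value on an element whose degree is
smaller by $2r$.
\end{proof}

\section{Descendant invariants and a rational curve}\label{sec:desc}

\subsection{The curve}
Let $g\in\fm[x]$ and $\Lambda\in\C^*$. The ring $\cA=\kk[w^{\pm1}]$ has
the involution $h\mapsto\bar h$ given by $w\mapsto w^{-1}$. The words
\emph{even} and \emph{odd}, for functions and $1$-forms in $w$, refer to
this involution. For $b\in\Lambda+\fm$ and $v\in\fm$ we put
\[
  x=v+b(w+w^{-1}),\qquad -g''(x)=V_0+\sum_{k\ge1}V_k(w^k+w^{-k}).
\]
The even elements of $\cA$ are the polynomials in $x$. The equations
$2r\log(b/\Lambda)=V_0$ and $rv=bV_1$ determine $b$ and $v$ by iteration.
They say that $\varphi_0:=r\log(bw)+\sum_{k\ge1}V_kw^{-k}$ satisfies
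\begin{equation}\label{eq:RH}
  \varphi_0+\bar\varphi_0=2r\log\Lambda-g''(x),\qquad
  \varphi_0=r\log x+O(x^{-2}).
\end{equation}
We define
\[
  \eta=r\log\zeta:=\tfrac12(\varphi_0-\bar\varphi_0).
\]
Then $\zeta\equiv w \bmod\fm$ and $\bar\zeta=\zeta^{-1}$, so
$\cA=\kk[\zeta^{\pm1}]$. A prime denotes $d/dx$ and a dot denotes
$d/d\eta$. The function $\nu:=\eta'$ has simple poles at $\zeta=\pm1$.

We write $\oint$ for $-\Res_{w=\infty}$. Suppose that the poles of a
form $\omega$, other than $0$ and $\infty$, lie at $\zeta^{2r}=1$. Then
\begin{equation}\label{eq:res}
  \oint\omega+\oint\bar\omega=\sum_{\zeta^{2r}=1}\Res\omega .
\end{equation}
In particular $\oint$ kills even forms without such poles.

Let $\delta$ be the derivative along a variation $\delta g$. By
$\delta x$ we mean the variation of $x$ with $\zeta$ fixed.

\begin{Lemma}\label{lem:var}
\textup{(1)} There is a function $F_0(g)$ with $F_0(0)=0$ and
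$\delta F_0=\oint\delta g\,d\varphi_0$. Its second derivative in the
direction $h_x$ is $Q(x):=-b^2((x-v)^2-4b^2)^{-2}$.

\textup{(2)} There is an odd $\Xi\in\cA$ with $d\Xi=\delta x\,d\eta$.
For every $\Psi\in w^{-1}\kk[[w^{-1}]]$ we have
$\oint\delta g\,d(\Psi')=2\oint\Xi\,d\Psi$.
\end{Lemma}

\begin{proof}
Write $\delta g'=\gamma_0+\sum_{k\ge1}\gamma_k(w^k+w^{-k})$ and
$\chi=-\sum_{k\ge1}\gamma_kw^{-k}$. Vary $\varphi_0$ with $x$ fixed and
multiply by $dx$. The resulting form has poles only at $w=0$, so it is
$d\chi$ by \eqref{eq:RH}. Hence the derivative of
$\oint\delta g\,d\varphi_0$ along a second variation is
$-\sum k\gamma_k\tilde\gamma_k$, which is symmetric. For $\delta g=h_x$
we have $\gamma_k=-w^{-k}/(b(w-w^{-1}))$, and (1) follows.

Put $\Xi=(\bar\chi-\chi)/2$. The variation of $\eta$ with $x$ fixed is
$-\nu\,\delta x$, so $d\Xi=\delta x\,d\eta$. Since
$\oint\chi\,d\Psi=0$, we get
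$-\oint\delta g'\,d\Psi=\oint(\chi+\bar\chi)d\Psi=2\oint\Xi\,d\Psi$.
\end{proof}

\subsection{The formula}
For the moment regard $K$, $c$, $e_X$ as variables of degrees $1,1,2$,
and discard all terms of degree greater than $2$. We impose $c=0$ if
$r=1$, and $c^2=K^2$ if $r=2$. Put
\[
  \psi^\circ:=-\frac K2\log(1-\zeta^{-2r})
  +\frac c2\log\frac{\zeta-i}{\zeta+i},
\]
expanded in $\zeta^{-1}$. There is a unique odd $D\in\cA$ such that
$\psi:=\psi^\circ+D+\text{const}$ vanishes at $w=\infty$. We define
\begin{gather}
  \cN:=-\frac1{4\Lambda^2}\prod_{\zeta=\pm1}(\zeta\partial_\zeta)^2x,\notag\\
  F(g):=F_0\;\underbrace{-\;2\oint\psi^\circ x\,d\eta}_{F_1}
  \;+\underbrace{\oint\psi^\circ dD+\frac{e_X-2K^2}{48}\log\cN
  -\frac{e_X}8\log\frac b\Lambda}_{F_2}.\label{eq:F}
\end{gather}
Replacing $\kk$ by $\kk\otimes H^*(X)$, we can evaluate $F$ on a
polynomial $g$ with coefficients in $\fm\otimes H^*(X)$. The value lies
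in $\kk\otimes H^*(X)$.

\begin{Theorem}\label{thm:desc}
Put $\hat\rho(g):=\rho(g+\frac12\td_2\,g'')$. Then
\[
  \int_{[M_n]^\vir}e^{\int_X\hat\rho(g)}=
  \begin{cases}
  [p^\vd]\,\exp\int_XF(g)&(r=1),\\[2pt]
  [p^\vd]\,\sumSW\exp\int_XF(g)&(r=2).
  \end{cases}
\]
For $r=2$ this holds whenever all sheaves in $M_n$ are stable.
\end{Theorem}

\subsection{The derivative of $F$}
Write $d\psi=(\sigma-\frac K2\coth\eta)\,d\eta$. The function $\sigma$ is
even. It is regular at $\zeta=\pm1$, and $\sigma\,d\eta$ has simple poles
with residues $\pm c/2$ at $\zeta=\pm i$. Put $\eta_1=\nu\sigma$, and
consider the odd form
\begin{equation}\label{eq:omega}
  \omega:=\Bigl(-\frac{\nu\sigma^2}2\coth\eta
  -\frac{e_XQ}{2\nu}\coth\eta+\frac{4K^2+e_X}{24}\dot\nu
  +\frac{K^2\dot\nu}{4\sinh^2\eta}
  -\frac{3K^2\nu\cosh\eta}{8\sinh^3\eta}\Bigr)d\eta .
\end{equation}
Being odd, it has no residue at $\zeta=\pm1$. So there is an odd
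function $S$ such that, away from $0$ and $\infty$, the form $dS-\omega$
has at most simple poles at $\zeta=\pm i$ (none if $r=1$). We add to $S$
an odd element of $\cA$ so that
\[
  \psi_2:=S-\frac K2\,\eta_1\coth\eta+\text{const}
\]
vanishes at $w=\infty$. Put $\eta_2=S'$ and
$\varphi=\varphi_0+\psi'+\psi_2'$.

\begin{Proposition}\label{prop:grad}
$\delta F=\oint\delta g\,d\varphi$.
\end{Proposition}

\begin{proof}
In degree $1$ we have
\begin{equation}\label{eq:dF1}
  \delta F_1=-2\oint\psi^\circ d\Xi=2\oint\Xi\,d\psi ,
\end{equation}
since $\Xi\,dD$ is even. We conclude by Lemma~\ref{lem:var}(2).

In degree $2$ the same lemma and \eqref{eq:res} show that the right
hand side of the assertion is
\[
  2\oint\Xi\,d\psi_2=\sum_{\zeta^{2r}=1}\Res\Xi\,dS
  +K\oint\nu\,\delta x\,\sigma\coth\eta\,d\eta .
\]
The variation of $\psi$ with $x$ fixed is
$\delta D-\nu\,\delta x\,\dot\psi+\text{const}$. It vanishes at
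$w=\infty$, so its product with $d\psi$ is killed by $\oint$. As
$\delta D\,dD$ is even, we get
\begin{align*}
  \delta\oint\psi^\circ dD&=-\oint\delta D\,d\psi
  =-\oint\nu\,\delta x\,\dot\psi^2d\eta\\
  &=K\oint\nu\,\delta x\,\sigma\coth\eta\,d\eta
  -\frac12\sum_{\zeta^{2r}=1}\Res\nu\,\delta x
  \Bigl(\sigma^2+\frac{K^2}4\coth^2\eta\Bigr)d\eta .
\end{align*}
So it remains to show that the variation of the two logarithms in
\eqref{eq:F} is the sum over $\zeta^{2r}=1$ of the residues of
\[
  \Xi\,dS+\frac12\nu\,\delta x
  \Bigl(\sigma^2+\frac{K^2}4\coth^2\eta\Bigr)d\eta .
\]
At each point we use the local coordinate $\tau=\eta-\text{const}$, and
write $x=\sum x_j\tau^j$, $\nu=\sum\nu_j\tau^j$.

At $\zeta=\pm i$ we may subtract a constant from $\Xi$, so that
$\Xi=\delta x_0\tau+\frac12\delta x_1\tau^2+\cdots$. Then we may replace
$dS$ by $\omega$. The terms with $\sigma^2$ give
$\frac1{16}c^2\nu_0\delta x_1$. The other terms give $K^2$ times
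\[
  \tfrac14\nu_1\delta x_0
  -\tfrac38\bigl(\nu_1\delta x_0+\tfrac12\nu_0\delta x_1\bigr)
  +\tfrac18(\nu_1\delta x_0+\nu_0\delta x_1)=-\tfrac1{16}\nu_0\delta x_1 .
\]
So the residue vanishes, because $c^2=K^2$.

At $\zeta=\pm1$ we have $\Xi=\delta x_0\tau+\frac13\delta x_2\tau^3+\cdots$
and $\nu_{-1}=1/(2x_2)$. We again replace $dS$ by $\omega$. The terms
with $\sigma^2$ have no residue in total. The four other terms with $K^2$
give $K^2$ times
\begin{multline*}
  -\tfrac16\nu_{-1}\delta x_0
  +\bigl(\tfrac14\nu_1\delta x_0-\tfrac1{12}\nu_{-1}\delta x_2
     +\tfrac1{12}\nu_{-1}\delta x_0\bigr)
  -\bigl(\tfrac38\nu_1\delta x_0+\tfrac18\nu_{-1}\delta x_2\bigr)\\
  +\bigl(\tfrac18\nu_1\delta x_0+\tfrac18\nu_{-1}\delta x_2
     +\tfrac1{12}\nu_{-1}\delta x_0\bigr)
  =-\tfrac1{24}\,\delta\log x_2 .
\end{multline*}
We have $x_0=v\pm2b$ and
$Q=-\frac1{16}(x-x_0)^{-2}\pm\frac1{32b}(x-x_0)^{-1}+O(1)$. So the two
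terms with $e_X$ give $e_X$ times
\[
  \Bigl(\frac{\delta x_0+\delta x_2}{48x_2}\mp\frac{\delta x_0}{32b}\Bigr)
  -\frac{\delta x_0}{48x_2}.
\]
The sum over $\zeta=\pm1$ is
$\frac1{48}(e_X-2K^2)\,\delta\log\cN-\frac18e_X\,\delta\log b$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:desc} under \eqref{eq:star}}
The expression $\exp\int_XF(g)$ defines a linear functional on $\DD$. We
check that it satisfies Proposition~\ref{prop:Hecke}.

Inserting $Y(x)^{\pm1}$ amounts to multiplying by $x^{\pm r}$ and adding
$\pm\Delta\,(h_x-\frac12\td_2h_x'')$ to $g$, where
$\Delta\in H^*(X\times X)$ is the diagonal. We have
$\Delta^2=e_X\Delta$ and $\Delta^3=0$. So by Lemma~\ref{lem:var}(1) and
Proposition~\ref{prop:grad}, the insertion multiplies $\exp\int_XF(g)$ by
\[
  \exp\bigl(\pm\hat\varphi(x)+\tfrac12e_XQ(x)\bigr),\qquad
  \hat\varphi:=\varphi-\tfrac12\td_2\,\varphi_0'' .
\]
By construction
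$\hat\varphi=r\log\Lambda+U+\hat\eta-\frac K2(\log\sinh\hat\eta)'$, where
\[
  2U=-g''+\tfrac12\td_2\,g'''',\qquad
  \hat\eta=\eta+\eta_1+\eta_2-\tfrac12\td_2\,\eta'' .
\]
The polynomial $G$ attached to $g+\frac12\td_2g''$ is
$-U(x+K/2)-U(x-K/2)$. Expanding in $K$, we find that \eqref{eq:DS} is
$\Lambda^r\exp(U(x+K/2)+\int_XF)$ times
\[
  2\cosh\hat\eta+e_XQ\cosh\eta
  +K^2\Bigl(\frac{3\eta'^2\cosh\eta}{4\sinh^2\eta}
  -\frac{\eta''}{2\sinh\eta}-\frac{\eta''\sinh\eta}4\Bigr).
\]
The components of this expression in degrees $0$, $1$, $2$ are
\[
  2\cosh\eta,\qquad 2\nu\sigma\sinh\eta,\qquad
  2\sinh\eta\;\frac{dS-\omega}{dx};
\]
this is the reason for the definition \eqref{eq:omega}. They are even
elements of $\cA$, hence polynomials in $x$.

By Lemma~\ref{lem:unique} it remains to compare initial values. For
$r=1$ we only need $\int_XF(0)=0$, which is clear. For $r=2$ take
$g=-\gamma x^2/2$ with $\gamma=\gamma_0+\alpha+\lambda\,\mathrm{pt}$. Then
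$b=\Lambda e^{\gamma/4}$, $v=0$, $\zeta=w$, $D=0$, $\cN=e^{\gamma/2}$, and
\[
  F(g)=-4\Lambda^2(e^{\gamma/2}-1)+4ic\Lambda e^{\gamma/4}
  -\tfrac14\td_2\,\gamma .
\]
Since $\int_X\hat\rho(g)=\mu(\gamma)-\chi_h\gamma_0$, the value of our
functional on $e^{\mu(\gamma)}$ is
\[
  \exp\Bigl(\tfrac34\chi_h\gamma_0
  +p^2e^{\gamma_0/2}\bigl(2\lambda+\tfrac12(\alpha^2)\bigr)
  -pe^{\gamma_0/4}(c,\alpha)\Bigr).
\]
This agrees with \eqref{eq:Witten}, because $\mu(1)=(\vd+3\chi_h)/4$. \qed

\subsection{Removing the assumption \eqref{eq:star}}\label{subsec:remove}
Suppose only that all sheaves in $M_H(\xi,n)$ are stable. We twist by a
large multiple of $H$, so that Mochizuki's formula
\cite[Th.~1.4.6]{Mo} applies. It expresses
$\int_{[M]^\vir}e^{\int_X\hat\rho(g)}$ as the coefficient of $p^\vd$ in
$\sum_a\SW(a)\Res\mathcal B(a,\xi;g)$. Here $\mathcal B$ is a generating
function of equivariant integrals over products of two Hilbert schemes.
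It does not involve $H$, and the residue is taken in the equivariant
parameter. By the argument of \cite{EGL} and \cite[\S5]{GNY1},
$\mathcal B$ is a product of universal series. The exponents are the
intersection numbers formed from $a$, $\xi$, $K$, $e_X$ and the
coefficients of $g$.

Blow up $j$ points, with exceptional curves $C_1,\dots,C_j$. Replace
$\xi$ by $\xi+\sum C_l$, keep $n$, pull back $g$, and insert
$\prod\mu(C_l)$. Then $\vd$ increases by $j$, and Mochizuki's formula
still applies for polarizations close to $H$. The Seiberg-Witten classes
are the $a+\sum_{l\in J}C_l$ for $J\subset\{1,\dots,j\}$, with invariant
$\SW(a)$. So after summing over $J$, the series $\mathcal B$ is
multiplied by the $j$-th power of a series which is independent of $a$.
For $g=0$ this series is $-p$, by the explicit expression for
$\mathcal B$ in \cite[\S8.1]{GNY2}. In general it is therefore
$-p(1+\text{nilpotent})$. Hence $(-1)^j$ times the integral on the
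blow-up is a polynomial in $j\ge0$.

The right hand side of Theorem~\ref{thm:desc} is likewise multiplied by
the $j$-th power of an expression $-p(1+\text{nilpotent})$, and gives a
second polynomial in $j$. For $j\ge1$ the class $\xi+\sum C_l$ has odd
degree on $C_1$, so \eqref{eq:star} holds for a general polarization.
Thus the two polynomials agree for $j\ge1$, and hence for $j=0$. This
completes the proof of Theorem~\ref{thm:desc}. \qed

\section{Multiplicative genera}\label{sec:genera}

From now on $p$ is a formal variable. Each power of $p$ involves finitely
many descendants. So Theorem~\ref{thm:desc} applies to every power series
$g$ in $x$ and $p$ for which $g''(0)$ is topologically nilpotent. The
ring $\cA$ becomes $\C[w^{\pm1}][[p]]$, and $x\in p\cA$.

\subsection{The saddle point}\label{subsec:saddle}
Let $f\in1+x\C[[x]]$ and put $f_\pm(x)=\log f(x)\pm\log f(-x)$. The
equation
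\begin{equation}\label{eq:saddle}
  -g''(x)=\alpha+\oint\Bigl(f_+-\frac K2f_-'\Bigr)(x-x_1)\,d\varphi_0(x_1)
\end{equation}
determines $g''$ by $p$-adic iteration. The solution is invariant under
$x\mapsto-x$, so $x$ changes sign under $\zeta\mapsto-\zeta$. For $r=2$
we put
\[
  I:=\int_{\zeta=-i}^{\zeta=i}x\,\frac{d\zeta}\zeta\ \in H^*(X)[[p]].
\]

All other quantities are evaluated at the degree $0$ part of the
solution. There $x(\zeta)$, $b$ and $\cN$ are independent of $r$.
Consider the following linear problem. Given $\ell$, find
$\Psi=O(w^{-1})$ such that
\begin{equation}\label{eq:linear}
  R:=\Psi-\ell\in\cA,\qquad
  (R+\bar R)'=\oint f_+(x-x_1)\,d\Psi'(x_1).
\end{equation}
It has a unique solution, again by iteration. Let $D_1$, $D_2$, $D_0$ be
the odd part of $R$ for
\[
  \ell=\log(1-\zeta^{-2}),\qquad\log(1-\zeta^{-4}),\qquad
  \log\frac{\zeta-i}{\zeta+i}
\]
respectively. We define
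\begin{equation}\label{eq:beta}
  E_r:=\oint\log(1-\zeta^{-2r})\,dD_r,\qquad
  \beta:=\frac{E_2-4E_1-D_0(i)}4+\frac18\log\cN .
\end{equation}

\subsection{Comparison with Hilbert schemes}

\begin{Proposition}\label{prop:compare}
Write $\sum_np^{2n}\int_{X^{[n]}}\Phi_f(T)\,e^{\mu(\alpha)}
=\exp\mathcal G(\alpha)$. Then $\mathcal G(\alpha)$ is a universal linear
combination of $(\alpha^2)$, $(\alpha,K)$, $(K^2)$ and $\int_Xe_X$. If
$\Gamma$ is the coefficient of $\int_Xe_X$, then
\[
  \int_{[M]^\vir}\Phi_f(T^\vir)\,e^{\mu(\alpha)}
  =[p^\vd]\sumSW\exp\Bigl(4\mathcal G(\alpha/2)
  +\int_X(cI+\beta K^2-3\Gamma e_X)\Bigr).
\]
\end{Proposition}

\begin{proof}
We have $T^\vir=\chi_h\mathcal O-R\mathrm{Hom}(\cE,\cE)$. Let $\kappa$ be
the series with $2\kappa''=f_+-\frac K2f_-'$ and $\kappa=O(x^2)$.
Riemann-Roch gives
\[
  \log\Phi_f(T^\vir)=\int_X\cS(\hat\rho),\qquad
  \cS(\hat\rho):=-(\hat\rho\otimes\hat\rho)\bigl(\kappa(x_1-x_2)\bigr).
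\]
The term $\td_2$ of the Todd class has been absorbed into $\hat\rho$.

We expand in cumulants, for each Seiberg-Witten class separately. By
Theorem~\ref{thm:desc}, the joint cumulant of $j$ classes $\hat\rho(x^k)$,
as a class on $X^j$, is the corresponding derivative of $F$ pushed
forward from the small diagonal. So the logarithm of the expectation of
$\exp(\mu(\alpha)+\int_X\cS)$ is the integral over $X$ of a sum over
connected graphs. The vertices are derivatives of $F$ at $-\alpha x^2/2$,
and the edges are the Hessian of $\cS$. A graph with $l$ loops carries
the excess intersection factor $e_X^l$. Hence only trees and one loop
graphs contribute.

The function $F_0$ for $r=2$ is $g\mapsto4F_0(g/2)$, in terms of $F_0$ for
$r=1$. One loop graphs involve only degree $0$ data. Therefore their sum
is the same multiple of $e_X$ for the two ranks.

The sum over trees is the critical value, with respect to $h$ and
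$\hat\rho$, of
\[
  F(h-\alpha x^2/2)-\hat\rho(h)+\cS(\hat\rho).
\]
If we keep only $F_0$, the critical point is $g=h-\alpha x^2/2$ given by
\eqref{eq:saddle}. The critical value does not involve $e_X$, and its
value for $(r,\alpha)=(2,\alpha)$ is four times its value for
$(1,\alpha/2)$. Adding $F_1+F_2$ changes it by
\[
  F_1(g)+F_2(g)+\tfrac12\delta F_1 ,
\]
where $\delta$ is the first order displacement of the critical point
caused by $F_1$.

Since $x$ changes sign under $\zeta\mapsto-\zeta$, we have $F_1(g)=cI$.
Let $\chi$ be attached to the displacement as in the proof of
Lemma~\ref{lem:var}. The linearized critical point equation says that
$\Psi=\psi+\chi$ solves \eqref{eq:linear} for $\ell=\psi^\circ$. So
$D-\Xi=-\frac K2D_r+\frac c2D_0$, and \eqref{eq:dF1} gives
\[
  \oint\psi^\circ dD+\frac12\delta F_1
  =\oint\psi^\circ d\Bigl(-\frac K2D_r+\frac c2D_0\Bigr)
  =\frac{K^2}4E_r-\frac{c^2}4D_0(i).
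\]
Here the mixed terms vanish by the symmetry $\zeta\mapsto-\zeta$. The
remaining terms of $F_2$ are $-\frac1{24}K^2\log\cN$ and a multiple of
$e_X$ which is independent of $r$. Subtracting four times the result
for $r=1$ from the result for $r=2$, we get the assertion.
\end{proof}

\begin{Corollary}\label{cor:cobordism}
There are series $A,B,C\in1+p\,\C[[p]]$, depending only on $f$, with
\[
  \int_{[M]^\vir}\Phi_f(T^\vir)
  =[p^\vd]\,A^{\chi_h}B^{(K^2)}\sumSW C^{(c,K)} .
\]
They satisfy $A^2=\sum_np^{2n}\int_{K3^{[n]}}\Phi_f(T)$, $B(-p)=B(p)$ and
$C(-p)=C(p)^{-1}$.
\end{Corollary}

\begin{proof}
Put $\alpha=0$ and use $\int_Xe_X=12\chi_h-(K^2)$. The substitution
$(p,\zeta)\mapsto(-p,-\zeta)$ preserves $x$ and $\beta$, and changes the
sign of $I$.
\end{proof}

\section{The Seiberg-Witten curve}\label{sec:curve}

We now take $f(x)=x\theta(x+m)/(\theta(x)\theta(m))$, and replace $p$ by
$p\,\theta(m)$ in \S\ref{sec:genera}. Thus $\Lambda=ip\,\theta(m)$. We put
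$t=p^2$. In this section $q$ and $m$ are general complex numbers with
$|q|<1$.

Let $I_0$ be the degree $0$ part of $I$. We have
$f_-'=\partial_m\log(\theta(m+x)\theta(m-x))$. So by \eqref{eq:RH}, the
terms with $\alpha$ and $K$ in \eqref{eq:saddle} amount, to first order,
to the substitution $(p,m)\mapsto(pe^{\alpha/4},m-K/2)$. Hence
\begin{equation}\label{eq:cI}
  \int_XcI=\tfrac14(c,\alpha)\,p\partial_pI_0-\tfrac12(c,K)\,\partial_mI_0 .
\end{equation}
Our aim is to express $I_0$ and $\beta$ in terms of a curve of genus two.

\subsection{The curve of genus two}\label{subsec:sheets}
Take the degree $0$ solution of \eqref{eq:saddle} for $r=1$, and let
$\rho_j=\oint x^{2j}d\varphi_0$. We have
$f(x)f(-x)=x^2(\wp(x)-\wp(m))$. Give $\wp$, $E_4$, $E_6$ the weights $2$,
$4$, $6$. By homogeneity,
\begin{equation}\label{eq:weight}
\begin{gathered}
  \text{the coefficients of $\Lambda^N$ in $\rho_j$, $I_0$, $\beta$ are
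  polynomials in $\wp,E_4,E_6$}\\
  \text{of weights $N-2j$, $N-1$, $N$ respectively.}
\end{gathered}
\end{equation}
(Here $E_4$, $E_6$ are the Eisenstein series.) We define $\sY(x)$ by
\begin{equation}\label{eq:Y}
  \log\sY(x)=\sum_{j\ge0}\frac{\rho_j}{(2j)!}\,\partial_x^{2j}\log\theta(x),
\end{equation}
and put $\sY_j=\sY(x+jm)$ and $W_j=t^j\,\sY_j/\sY_{j-1}$ for $j\in\Z$. Then
\begin{equation}\label{eq:symm}
  W_j(x+m)=t^{-1}W_{j+1}(x),\qquad W_j(-x)=t/W_{1-j}(x).
\end{equation}
The ratios $W_k/W_j$ are series in $t$ whose coefficients are elliptic
functions of $x$, with poles at multiples of $m$.

Up to monomials, the Laurent expansions at $x=0$ of all series below lie
in $\C[[x,p/x]]$. We regard them as expansions at $w=\infty$. Then
$\oint$ is the residue at $x=0$, taken for each power of $p$, and an even
element of $\cA$ has no pole at $x=0$.

Since $\sY e^{-\varphi_0}$ is an invertible power series in $x$, equations
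\eqref{eq:RH} and \eqref{eq:saddle} become
$\sY\bar\sY=t\,\sY_1\sY_{-1}$. In other words,
\[
  \overline{W_0}=W_1,\qquad W_1/W_0=\zeta^{-2}.
\]
The other $W_j$ are regular at $x=0$, so they are even. Consider
\[
  P(x,W):=\sY(x)\prod_{j\ge1}\Bigl(1-\frac{W_j}W\Bigr)
  \prod_{j\le0}\Bigl(1-\frac W{W_j}\Bigr),
\]
a product of the kind used in \cite{NP}.

\begin{Lemma}\label{lem:Theta}
Up to a factor independent of $x$ and $u$, the series $P(x,pe^{-u})$ is
\[
  \Theta(x,u):=\sum_{k\in\Z}(-1)^kp^{k^2}e^{ku}\,\theta(x+km).
\]
\end{Lemma}

\begin{proof}
The factor
$\sY(1-W_1/W)(1-W/W_0)=\sY_{-1}(W_0+W_1-W-W_0W_1/W)$ is even. So $P$ has
no pole at $x=0$. By \eqref{eq:symm} we have $P(x+m,W)=-W\,P(x,tW)$.
Hence $P$ is entire in $x$, and
$P=\sum_k(-1)^kt^{k(k+1)/2}W^{-k}P_0(x+km)$ for some $P_0$. This $P_0$
has the same multipliers as $\theta(x)$, so it is a multiple of it.
\end{proof}

Put $W_0=pe^{-u}$. Then $e^{-u}=-i\zeta+O(p)$ is a coordinate for $\cA$,
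and $x=x(u)$ is the solution of $\Theta(x,u)=0$ with
\[
  x(u)=p\,\theta(m)(e^u-e^{-u})+O(p^2).
\]
We have $\Theta(-x,-u)=-\Theta(x,u)$. So $x$ vanishes at $u=0$ and
$u=\pi i$, and these are the points $\zeta=i$ and $\zeta=-i$. From
$2\,d\zeta/\zeta=d\bar u-du$ we get
\begin{equation}\label{eq:I0}
  I_0=\int_0^{\pi i}x(u)\,du .
\end{equation}
Put $s=dx/du$. Let $s_0,s_1$ be the values of $s$ at $u=0,\pi i$, and let
$s_0'',s_1''$ be those of $d^2s/du^2$. The rest of this section proves
the following.

\begin{Proposition}\label{prop:beta}
$\displaystyle e^{8\beta}=\frac{(s_0-s_1)^4}{64\Lambda^2\,s_0''s_1''}$.
\end{Proposition}

We first rewrite the linear problem \eqref{eq:linear}. Let $\Psi$ be a
series in $p$ whose coefficients are linear combinations of $1$ and the
$\partial_x^k\log\theta(x)$ with $k\ge1$. By the definition of $f$, its
principal part at $x=0$ solves \eqref{eq:linear} if
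\begin{equation}\label{eq:linear2}
  R:=\Psi-\ell\in\cA,\qquad R+\bar R=\Psi(x+m)+\Psi(x-m)+\text{const}.
\end{equation}
Passing to the principal part does not change the odd part of $R$.

\subsection{The five term relation}
For a sign $\ve$ and $j<k$, put $\ell^\ve_{jk}=\log(1-\ve W_k/W_j)$ and
\[
  \ell^\ve=\ell^\ve_{01}=\log(1-\ve\zeta^{-2}),\qquad
  A^\ve=\sum_{k\ge2}\ell^\ve_{0k},\qquad
  B^\ve=\sum_{j\le-1}\ell^\ve_{j1}.
\]
Then $A^\ve,B^\ve\in\cA$. By \eqref{eq:symm} they are exchanged by
$\zeta\mapsto-\zeta$. We write $(h_1,h_2)=\oint h_1dh_2$ and
$[h]=\oint h\,d\zeta/\zeta$.

\begin{Lemma}\label{lem:five}
$\displaystyle E_2-4E_1=\sum_{\zeta^4=1}\bigl(A^-(\zeta)-A^+(\zeta)\bigr)$.
\end{Lemma}

\begin{proof}
Consider $\Psi=\sum_{j\le0<k}\ell^\ve_{jk}$. For $l\ne0$ it is symmetric
in $W_l$ and $W_{l+1}$, so it has no pole at $x=-lm$. With
$C=\sum_{j\le-1,\,k\ge2}\ell^\ve_{jk}$ we have
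\[
  \Psi=\ell^\ve+A^\ve+B^\ve+C,\quad
  \Psi(x+m)=A^\ve+\bar A^\ve+C,\quad \Psi(x-m)=B^\ve+\bar B^\ve+C.
\]
So $\Psi$ solves \eqref{eq:linear2} for $\ell=\ell^\ve$. Put
$e(\ve,\ve')=(\ell^\ve,A^{\ve'}-\bar A^{\ve'})$. We conclude that
$E_1=e(+,+)$ and $E_2=\sum_{\ve,\ve'}e(\ve,\ve')$.

Let $\ve_3=\ve_1\ve_2$. Consider the elliptic forms
$\ell^{\ve_3}_{jl}\,d\ell^{\ve_2}_{kl}$ for $j<k<l$. Translation by $m$
shifts the three indices. Hence the sum of their residues at $x=0$
vanishes, by the residue theorem. Triples which contain neither $0$ nor
$1$ contribute nothing. Those which contain exactly one of them cancel
in pairs, by \eqref{eq:res}. Therefore
\begin{equation}\label{eq:recip}
  \sum_{l\ge2}(\ell^{\ve_3}_{0l},\ell^{\ve_2}_{1l})
  =(\ell^{\ve_2},B^{\ve_3})=(\ell^{\ve_2},A^{\ve_3}).
\end{equation}

Write $\ell_z=\log(1-z)$. The form
\[
  \ell_{z_1}d\ell_{z_2}-\ell_{z_1}d\ell_{z_1z_2}-\ell_{z_1z_2}d\ell_{z_2}
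  -\ell_{z_1z_2}\,dz_1/z_1
\]
over $\C[[z_1,z_2]]$ is closed, hence exact. This is the differential
form of the five term relation. Substitute $z_1=\ve_1W_1/W_0$ and
$z_2=\ve_2W_l/W_1$, apply $\oint$, sum over $l\ge2$, and use
\eqref{eq:recip}. We get
\[
  (\ell^{\ve_1},\bar A^{\ve_2})-(\ell^{\ve_1},A^{\ve_3})
  -(\ell^{\ve_2},A^{\ve_3})=-2[A^{\ve_3}].
\]
For $h\in\cA$ we have
$(\ell^\ve,h+\bar h)=2[h]-\sum_{\zeta^2=\ve}h(\zeta)$, as one checks on
monomials. Put $v(\ve,\ve')=\sum_{\zeta^2=\ve}A^{\ve'}(\zeta)$. Then the
last relation becomes
\[
  e(\ve_1,\ve_2)+e(\ve_1,\ve_3)+e(\ve_2,\ve_3)
  =v(\ve_1,\ve_3)+v(\ve_2,\ve_3)-v(\ve_1,\ve_2)+2[A^{\ve_2}].
\]
Subtract the case $(+,+,+)$ from the case $(-,+,-)$. The nonlocal term
$[A^+]$ cancels, and we get the assertion.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:beta}}
The series $\Theta$ is a Riemann theta function of genus two with odd
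characteristic. For small general $p$, its zero locus $\Sigma$ is a
smooth curve in its Jacobian, and $x(u)$ converges. The function $s$ is
the hyperelliptic map of $\Sigma$. The points $(0,0)$ and $(0,\pi i)$ are
Weierstrass points. They are the two zeros on $\Sigma$ of
$\tilde\Theta(x,u):=\Theta(x,u+\pi i)$. The zeros of $\Theta_x$ on
$\Sigma$ are the poles of $s$. Put $h=\tilde\Theta/\Theta_x$. Its square
is a meromorphic function on $\Sigma$, and by comparing divisors
\[
  h^2=\lambda\,(s-s_0)(s-s_1)
\]
for a constant $\lambda$. The product of the values of $dh/du$ at the two
Weierstrass points is $-(s_0-s_1)^2$. Comparing leading terms there, we get
\begin{equation}\label{eq:lambda}
  \lambda^2=-\frac{4(s_0-s_1)^2}{s_0''s_1''}.
\end{equation}

Let $\Pi(W)$ be the product of the factors of $P/\sY$ with $j\ne0,1$.
Then $\log\Pi(\ve W_0)=A^\ve+\bar B^\ve$. So Lemma~\ref{lem:five} gives
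\[
  e^{2(E_2-4E_1)}=\prod_{\zeta^4=1}\frac{\Pi(-W_0)}{\Pi(W_0)}.
\]
The factors at $\zeta=\pm i$ cancel, since there $x=0$ and $W_0=\pm p$.
At $\zeta=\pm1$ we have $W_0=W_1$, $s=0$ and $d\zeta/\zeta=-du$. Hence,
by Lemma~\ref{lem:Theta},
\[
  \frac{\Pi(-W_0)}{\Pi(W_0)}=-\frac{\tilde\Theta}{2\Theta_{uu}},\qquad
  (\zeta\partial_\zeta)^2x=-\frac{\Theta_{uu}}{\Theta_x}.
\]
The product of these two expressions is $h/2$. The points $\zeta=\pm1$
are exchanged by $(x,u)\mapsto(-x,-u)$, which changes the sign of $h$.
Therefore
\begin{equation}\label{eq:edge}
  e^{2(E_2-4E_1)}\,\cN=\frac{\lambda s_0s_1}{16\Lambda^2}.
\end{equation}

It remains to compute $D_0(i)$. Since $1/s=-\partial_x\log W_0$, the
function
\[
  J(x):=\frac12\log\frac{s-s_0}{s-s_1}
\]
is a series in $p$ whose coefficients are elliptic in $x$, with poles
only at $0$ and $m$. Let $\ell=\log\frac{\zeta-i}{\zeta+i}$. Near $x=0$
we have $J(x)=\ell+R_0$ with $R_0\in\cA$, because $s-s_0$ and $s-s_1$
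have double zeros at $\zeta=i$ and $\zeta=-i$, and no other zeros. By
\eqref{eq:symm} we then have $J(x+m)=-\ell+\bar R_0+\text{const}$. So the
principal parts of $J$ at $0$ and $m$ are opposite. Hence
$J(x)=\Psi(x)-\Psi(x-m)+\text{const}$, where $\Psi$ is a series in the
$\partial_x^k\log\theta(x)$. The same two formulas show that $\Psi$
solves \eqref{eq:linear2}. Thus $D_0$ is the odd part of $R_0$, and
$2D_0(i)=R_0(i)-R_0(-i)$.

At $\zeta=i$ we have $2\,d\zeta/\zeta=(s_0/s_1-1)\,du$. This gives
$e^{2R_0(i)}=8s_0''s_1^2/(s_0-s_1)^3$. In the same way
$e^{-2R_0(-i)}=8s_1''s_0^2/(s_1-s_0)^3$. Hence
\[
  e^{4D_0(i)}=-\frac{64\,s_0''s_1''s_0^2s_1^2}{(s_0-s_1)^6}.
\]
Together with \eqref{eq:beta}, \eqref{eq:lambda} and \eqref{eq:edge}, this
proves the square of the assertion. Both sides of the assertion are
$1+O(p)$, so we are done. \qed

\section{Computation}

We now regard everything as a power series in $p$ and $q$, whose
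coefficients are Laurent polynomials in $y^{1/2}$. Let $\theta(n,l)$ be
the Fourier coefficients of $\theta$, and put
\[
  \fa:=\sum_{\substack{j,d\ge1\\ j,d\text{ odd}}}\ \sum_{n\ge0,\ l}
  \frac{\theta(dn,l)}{j^2}\,(p^dq^ny^l)^j .
\]

\begin{Proposition}\label{prop:product}
$I_0=-4\fa$ and
$e^{8\beta}=\sL_0(\phi_{0,2};p^4)^4\,\sL_0(\phi_{0,1};p^2)^{-2}$.
\end{Proposition}

We use standard facts on weak Jacobi forms and their Hecke operators
\cite{EZ}.

\subsection{A uniqueness lemma}
A star indicates that $q$ is replaced by $t$, as in $\theta_*$ and
$\wp_*$. Put $z=m/2$. For $k\in\{0,-1\}$ we consider two properties of a
series $U$.

\begin{enumerate}
\item[(a)] For $N\ge1$, the function $\theta(m)^{-N}[p^N]U$ of $m$ is
elliptic for the lattice of $q$, with poles only at lattice points. Its
Laurent coefficient of $m^j$ is a modular form of weight $N+k+j$ for
$\SL_2(\Z)$.
\item[(b)] For $n\ge1$, the function $\theta_*(m)^{-2n}[q^n]U$ of $z$ is
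elliptic for the lattice of $t$. Its poles lie at the four $2$-torsion
points and have order at most $2n$. Its Laurent coefficient of $z^j$ is a
modular form of weight $2n+k+j$ for $\Gamma(2)$.
\end{enumerate}

\begin{Lemma}\label{lem:Aoki}
If $U$ satisfies \textup{(a)} and \textup{(b)}, and vanishes both at $p=0$
and at $q=0$, then $U=0$.
\end{Lemma}

\begin{proof}
Suppose not. Let $N\ge1$ and $n\ge1$ be the smallest exponents of $p$ and
of $q$ which occur in $U$. The function in (a) cannot vanish at $m=0$, so
its leading coefficient has weight at most $N$. This nonzero modular form
is $O(q^n)$. Hence $12n\le N$.

The function in (b) vanishes to order at most $6n$ at $z=0$, so its
leading coefficient has weight at most $8n$. This form is $O(p^N)$. A
nonzero form of weight $w$ for $\Gamma(2)$ vanishes to order at most
$w/2$ in $p$. Hence $N\le4n$, a contradiction.
\end{proof}

We apply the lemma to $I_0+4\fa$ with $k=-1$. We also apply it, with
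$k=0$, to the difference of the logarithms of the two sides of the second
identity. Both series vanish at $p=0$.

Property (a) holds for $I_0$ and $\beta$ by \eqref{eq:weight}. The
coefficients of $p^N$ in $\fa$, $\log\sL_0(\phi_{0,1};p^2)$ and
$\log\sL_0(\phi_{0,2};p^4)$ are Hecke transforms of $\theta$,
$\phi_{0,1}$ and $\phi_{0,2}$, up to sign. They are weak Jacobi forms of
index $N/2$ and weight $k$, with the multipliers of $\theta^N$. So they
satisfy (a) too.

\subsection{The constant term in $q$}
Let $\vartheta(u)=\sum_k(-1)^kp^{k^2}e^{ku}$. At $q=0$ the equation
$\Theta=0$ and the triple product identity give
\[
  x(u)=x_0(u):=\log\frac{\vartheta(u-z)}{\vartheta(u+z)}
  =\sum_{j\ge1}\ \sum_{d\ge1\text{ odd}}\frac{p^{jd}}j
  (e^{jz}-e^{-jz})(e^{ju}-e^{-ju}).
\]
So \eqref{eq:I0} gives $I_0=-4\fa$ at $q=0$.

Let $\omega_0=\log p$ and $\omega_1=\omega_0+\pi i$. At $q=0$ we have
\[
  s_0-s_1=Z(z):=2\,\partial_z\log\frac{\vartheta(z+\pi i)}{\vartheta(z)},
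  \qquad s_l''=2\wp_*'(z+\omega_l).
\]
All zeros and poles of these elliptic functions are $2$-torsion points.
Put $\{t\}=\prod_{n\ge1}(1-t^ny)(1-t^ny^{-1})$ and
$(t)=\prod_{n\ge1}(1-t^n)$. Writing the functions as quotients of theta
functions, we get
\[
  Z=4p(e^z-e^{-z})\frac{\{t^2\}^2(t^2)^4}{\{t\}(t)^2},\qquad
  s_0''s_1''=-4p^2(e^z-e^{-z})^2\,\frac{\{t^2\}^4(t)^{12}}{\{t\}^2}.
\]
By Proposition~\ref{prop:beta},
$e^{8\beta}=\bigl(\{t^2\}(t^2)^4\bigr)^4\bigl(\{t\}(t)^{10}\bigr)^{-2}$ at
$q=0$. This is the second identity at $q=0$.

\subsection{Modularity in $p$}
Put $\tilde x=x-z$ and $\tilde u=u-\log p$. Up to an invertible factor,
$\Theta$ is
\[
  \sum_{j,k\in\Z}(-1)^{j+k}q^{j(j+1)/2}t^{k(k+1)/2}
  \exp\bigl((j+\tfrac12)\tilde x+(k+\tfrac12)\tilde u
  +(j+\tfrac12)(k+\tfrac12)m\bigr).
\]
This is symmetric under $(\tilde x,q)\leftrightarrow(\tilde u,t)$. In
\S\ref{subsec:sheets} we solved $\Theta=0$ by
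$e^{-\tilde u}=\sY(\tilde x+z)/\sY(\tilde x-z)$. We exchange the roles of
the variables in this solution. By \eqref{eq:Y} and \eqref{eq:weight} the
result is
\[
  x(u)=x_0(u)+\sum_{n\ge1}q^n\theta_*(m)^{2n}
  \sum_{j=1}^nR_{n,j}\,\partial_u^{2j}x_0(u),
\]
where $R_{n,j}$ is a polynomial of weight $2n-2j$ in $\wp_*(m)$, $E_{4*}$,
$E_{6*}$. It is indeed our $x(u)$, since the simple root $x_0(u)$ has only
one deformation in $q$. We have $\partial_u^2x_0=\partial_z^2x_0$. So the
coefficient of $q^n\theta_*(m)^{2n}R_{n,j}$ in $I_0$, in $s_0-s_1$ and in
$s_l''$ is respectively
\[
  -Z^{(2j-2)},\qquad Z^{(2j)},\qquad 2\wp_*^{(2j+1)}(z+\omega_l).
\]

Let $\cR_w$ be the space of elliptic functions of $z$ with poles only at
$2$-torsion points, whose Laurent coefficient of order $j$ at each of
these points is a modular form of weight $w+j$ for $\Gamma(2)$. The poles
then have order at most $w$. The graded ring $\bigoplus\cR_w$ contains
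$\wp_*(2z)$, $\wp_*(z+\omega_l)$ and their derivatives. It also contains
$Z$, in weight $1$. Indeed $Z$ is antisymmetric about each $2$-torsion
point, and $Z'=2\wp_*(z+\omega_0)-2\wp_*(z+\omega_1)$. Comparing principal
parts, we get $Z''=\frac12Z^3-6\wp_*(\pi i)Z$. By induction
\[
  Z^{(2j)}/Z\in\cR_{2j},\qquad
  \wp_*^{(2j+1)}(z+\omega_l)/\wp_*'(z+\omega_l)\in\cR_{2j}.
\]
Hence $I_0$ satisfies (b). By Proposition~\ref{prop:beta}, so does
$8\beta+2\log\theta$.

We turn to the products. The exponents $\phi(dn,l)$ are symmetric in $d$
and $n$. The factor $\theta^2$ supplies the missing terms with $d=0$,
because $4\phi_{0,2}-2\phi_{0,1}=2(y-2+y^{-1})+O(q)$. So for $n\ge1$ the
coefficient of $q^n$ in
\[
  \log\bigl(\theta^2\,\sL_0(\phi_{0,2};p^4)^4\,\sL_0(\phi_{0,1};p^2)^{-2}\bigr)
\]
is a combination of the $n$-th Hecke transforms of $\phi_{0,2}$ and
$\phi_{0,1}$, evaluated at $t^2$ and $t$ respectively. Both are weak
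Jacobi forms for $\Gamma(2)$ of weight $0$ and index $4n$ in $z$. This
gives (b).

Finally write $t=e^{2\pi i\tau}$, and show the modulus of $\theta$ as its
first argument. Then
\[
  [q^n]\,\fa=\sum_{\substack{jd=2n\\ j\text{ odd}}}\frac1{j^2d}
  \sum_{l\bmod d}(-1)^l\,\theta\Bigl(\frac{j\tau+l}d;\,jm\Bigr).
\]
This is a Hecke sum over the left $\SL_2(\Z)$-cosets of integer matrices
of determinant $2n$ whose first column is nonzero modulo $2$. The sign
records whether the second column vanishes modulo $2$. These data are
invariant under right multiplication by $\Gamma(2)$. So the sum is a weak
Jacobi form for $\Gamma(2)$ of weight $-1$ and index $4n$ in $z$, and
$\fa$ satisfies (b). Proposition~\ref{prop:product} now follows from
Lemma~\ref{lem:Aoki}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
We need the series $\mathcal G$ of Proposition~\ref{prop:compare}. Let
$\mathsf E(\tau,m,\ve_1,\ve_2)=\prod_k\theta(\ve_k+m)/\theta(\ve_k)$, where
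now $q=e^{2\pi i\tau}$. Waelder's equivariant version \cite{Wa} of
\cite{BL} says that the generating function of the equivariant elliptic
genera of $(\C^2)^{[n]}$ is
\[
  \exp\sum_{j,d\ge1}\frac{t^{jd}}{jd}\sum_{l\bmod d}
  \mathsf E\Bigl(\frac{j\tau+l}d,\,jm,\,j\ve_1,\,j\ve_2\Bigr).
\]
On a toric surface we multiply these series over the fixed points. The
class $e^{\mu(\alpha)}$ replaces $t$ by $te^\alpha$ at each of them. We have
\[
  \int_X\ve_1\ve_2\,\mathsf E\,e^{d\alpha}
  =\frac{d^2}2\theta^2(\alpha^2)-d\,\theta\theta'(K,\alpha)
  +\frac12(\theta'^2-\wp\theta^2)(K^2)+\wp\theta^2\int_Xe_X .
\]
Toric surfaces determine the universal coefficients. Hence, with all
products taken at $s=p^2$,
\[
  e^{\mathcal G(\alpha)}=\sL_2(\theta^2)^{-(\alpha^2)/2}\,
  \sL_1(\theta\theta')^{(K,\alpha)}\,
  \sL_0\bigl(\theta'^2-\tfrac1{12}\phi_{0,1}\bigr)^{-(K^2)/2}\,
  \sL_0(\phi_{0,1})^{-\int_Xe_X/12}.
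\]
From the definition of $\fa$ we have
\[
  2\,p\partial_p\fa=\log\frac{\sL_1(\theta;-p)}{\sL_1(\theta;p)},\qquad
  2\,\partial_m\fa=\log\frac{\sL_0(\theta';-p)}{\sL_0(\theta';p)}.
\]
Substitute these formulas, \eqref{eq:cI} and
Proposition~\ref{prop:product} into Proposition~\ref{prop:compare}, and
use $\int_Xe_X=12\chi_h-(K^2)$. The exponent of $\sL_0(\phi_{0,1};p^2)$
becomes
\[
  -\chi_h+\bigl(\tfrac16+\tfrac1{12}-\tfrac14\bigr)(K^2)=-\chi_h ,
\]
and we obtain Theorem~\ref{thm:main}. \qed

\begin{Remark}\label{rem:GK}
The products are arranged differently in \cite{GK2}. Put
$\phi_{0,1/2}=-\theta'$ and $\phi_{0,3/2}=\wp'\theta^3$. Let
$\phi^{\mathrm{ev}}$ be the part of $\phi$ with even powers of $q$.
Separating even and odd $d$, we get
\[
  \sL_0(\phi;p)\,\sL_0(\phi;-p)=
  \frac{\sL_0\bigl(2\phi^{\mathrm{ev}}(q^{1/2},y)+\phi(q^2,y^2);p^2\bigr)}
       {\sL_0\bigl(\phi(q,y^2);p^4\bigr)} .
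\]
Differentiating $\theta(2m)=-\wp'\theta^4$ gives
$\frac12\phi_{0,2}+\theta'(2m)=2\phi_{0,1/2}\phi_{0,3/2}$. So in the term
$a=0$ of Theorem~\ref{thm:main}, the series raised to the power $(K^2)$ is
\[
  \frac{\sL_0(2\phi_{0,1/2}\phi_{0,3/2};p^4)\,\sL_0(-2\phi_{0,1/2};p)}
  {\sL_0\bigl(2\phi_{0,1/2}^2-2\phi^{\mathrm{ev}}_{0,1/2}(q^{1/2},y)
   -\phi_{0,1/2}(q^2,y^2);\,p^2\bigr)},
\]
which is the expression of G\"ottsche and Kool.
\end{Remark}

\end{document}
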